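\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=3.3cm,right=3.3cm,bottom=2.3cm,top=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\CH}{CH}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\pr}{\mathrm{pr}}

\title[The cohomological diagonal of quartic sixfolds]{Very general quartic sixfolds have no\\ cohomological decomposition of the diagonal}
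\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the diagonal of a very general quartic sixfold does not decompose even in cohomology.
The obstruction is the Steenrod square of an integral Hodge class on a quadric bundle whose discriminant contains two Kummer surfaces.
It follows that a very general quartic sixfold is stably birational to no variety of smaller dimension, and to only finitely many smooth quartic sixfolds.
\end{abstract}
\maketitle

\section{Introduction}
A smooth complex projective variety $X$ of dimension $n$ has a {\em cohomological decomposition of the diagonal} if
\begin{equation}\label{eq:dec}
[\Delta_X]=[X\times \mathrm{pt}]+[\Gamma]
\end{equation}
in $H^{2n}(X\times X,\ZZ)$, for a cycle $\Gamma$ supported on $D\times X$ with $D\subsetneq X$ closed. If \eqref{eq:dec} holds in $\CH_n(X\times X)$, one speaks of a {\em Chow decomposition}.
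Ottem \cite{Ott} proved that a very general quartic sixfold has no Chow decomposition, and is therefore stably irrational. Our main result rules out the weaker identity as well.

\begin{theorem}\label{thm:main}
Let $X\subset\PP^7_\CC$ be a very general quartic hypersurface and let $D\subsetneq X$ be closed. Every $6$-cycle supported on $D\times X$ acts on $H^6_\prim(X,\ZZ)$ as multiplication by an even integer. In particular, $X$ has no cohomological decomposition of the diagonal, not even with coefficients in $\ZZ/2$.
\end{theorem}

As usual, a property holds for a {\em very general} member of a family if the exceptions lie in countably many proper subvarieties of the base. One cannot replace ``even'' by ``divisible by 4'' (Remark~\ref{rem:sharp}).

Chow decompositions of very general hypersurfaces of degree at least 4 are now understood. After \cite{Ott}, they were excluded in all dimensions by Hotchkiss \cite{Hot} in degree at least 5 and by B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} for quartics. See Liang--Xu \cite{LX} for characteristic 2.
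These results do not imply Theorem~\ref{thm:main}, since Ottem \cite{OttRem} has found a rationally connected threefold with a cohomological decomposition but no Chow decomposition.

In dimension three, cohomological decompositions were excluded for very general quartic double solids by Voisin \cite{VoiInv} and for very general cubics by Engel--de Gaay Fortman--Schreieder \cite{EGFS}. For quartic threefolds, see \cite[Section~2]{VoiFano}. In \cite{VoiFano}, Voisin uses these results to show that the stable birational type of such a threefold determines it up to finitely many choices. She also points out that the non-existence of a cohomological decomposition is a missing input in higher dimensions. The usual specialization argument for it requires nodal degenerations, whereas those of \cite{Ott,Hot,BBPZ} are much more singular. Theorem~\ref{thm:main} provides this input for quartic sixfolds, and has the following consequences.

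\begin{corollary}\label{cor:main}
Let $X\subset \PP^7_\CC$ be a very general quartic hypersurface.
\begin{enumerate}[(i)]
\item\label{cor1} $\CH_0(X)$ is not universally supported on a proper closed subset of $X$.
\item\label{cor2} If a smooth projective variety $Y$ is stably birational to $X$, then $\dim Y\ge6$, and the Hodge structure $H^6(Y,\QQ)$ contains $H^6_\prim(X,\QQ)$.
\item\label{cor3} Up to isomorphism, only finitely many smooth quartic sixfolds are stably birational to $X$.
\end{enumerate}
\end{corollary}

In the terminology of \cite{VoiCubic}, part~\ref{cor1} says that the essential $\CH_0$-dimension of $X$ takes the largest possible value, 6. The theorem of \cite{Ott} says that it is not 0.

The proof rests on the following observation. On a smooth projective sixfold $V$, pullback by a cycle supported on $D\times V$ takes integral Hodge classes of degree 4 to algebraic classes (see Colliot-Th\'el\`ene--Voisin \cite{CTV}). The Steenrod square $\Sq^2$ turns this into a parity condition on the action of the cycle on $H^6(V)$. Part of the middle cohomology is visible on an affine open subset $U\subset V$. We therefore only have to specialize to $U$, and the singularities at infinity play no role.

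The variety we use is an open subset of
\begin{equation}\label{eq:intro}
s_0^2-xs_1^2-ys_2^2+xys_3^2=g_+g_-,\qquad g_\pm=xyz^2\mp(x^2-1)(y-1)(y-\lambda).
\end{equation}
Like the example in \cite{Ott}, this is a quadric of Colliot-Th\'el\`ene--Ojanguren type \cite{CTO}. The two cubic surfaces of \cite{Ott} are replaced by Kummer surfaces, whose transcendental cohomology is essential for us. To write \eqref{eq:intro} as a limit of quartics, we use the method of \cite[Section~4]{BBPZ}, with products of quadrics vanishing on a Segre variety.

The use of Steenrod squares to detect non-algebraic classes goes back to Atiyah--Hirzebruch \cite{AH2}. Benoist \cite{Ben} obtained obstructions from the fact that even squares preserve algebraic classes, and this is the form we need. Our Hodge class is built from a half-integral lift of a Brauer class, in the spirit of Hotchkiss's work on Severi--Brauer varieties \cite{HotPI}.

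Section~\ref{sec:criterion} contains the parity criterion, and Section~\ref{sec:kummer} verifies it for \eqref{eq:intro}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and Corollary~\ref{cor:main} in Section~\ref{sec:stable}.

One would like to have Theorem~\ref{thm:main} in every dimension $n\geq4$. We do not prove this. The argument below is specific to sixfolds, where $\Sq^2$ maps $H^4$ to the middle cohomology.

\section{Preliminaries}\label{sec:prelim}
We work over $\CC$ with singular cohomology, and cycles have integer coefficients. Let $V$ be a smooth projective variety of dimension $n$. An $n$-cycle $\Gamma$ on $V\times V$ acts on cohomology by
$$
\Gamma_*a=\pr_{2*}([\Gamma]\cdot\pr_1^*a),\qquad \Gamma^*a=\pr_{1*}([\Gamma]\cdot\pr_2^*a).
$$
These two maps are adjoint for the intersection pairing. We call a class in $H^{2k}(V,\QQ)$ {\em transcendental} if it lies in a Hodge substructure which contains no nonzero Hodge class. Transcendental classes form a subspace, are preserved by morphisms of Hodge structures, and are orthogonal to Hodge classes of complementary degree.

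For an integral class $a$, we write $\Sq^2a$ for the Steenrod square of its reduction modulo 2. If $a$ has degree 2, then $\Sq^2a=a^2$. For a morphism $f\colon W\to V$ of smooth projective varieties, the relative Wu formula \cite{AH1} reads
\begin{equation}\label{eq:wu}
\Sq^2(f_*a)=f_*(\Sq^2a+c_f\cdot a),\qquad\text{where } c_f=K_W-f^*K_V.
\end{equation}
Applying this with $a=1$ to resolutions of subvarieties shows that $\Sq^2$ of an algebraic class is the reduction of an algebraic class.

Now let $Z$ be a projective K3 surface, with transcendental lattice $T(Z)=\NS(Z)^\perp$. For $B\in H^2(Z,\ZZ)$, we denote by $B^T$ its orthogonal projection to $T(Z)_\QQ$. The Kummer sequence gives a surjection $H^2(Z,\ZZ)\to\Br(Z)[2]$ with kernel $\NS(Z)+2H^2(Z,\ZZ)$. Since $H^2(Z,\ZZ)$ is unimodular, $B$ has nonzero image if and only if $B\cdot u$ is odd for some $u\in T(Z)$ (see \cite[Chapter~18]{Huy}).

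When a variety maps to $Z$, we use the same letter for a class on $Z$ and for its pullback.

\begin{lemma}\label{lem:compact}
Let $u\in T(Z)_\QQ$ and let $Z^\circ\subset Z$ be a dense open subset. Then $u$ lies in the image of $H^2_c(Z^\circ,\QQ)$. In particular, if $W\to Z$ is proper and $a\in H^*(W,\QQ)$ vanishes on the preimage of $Z^\circ$, then $u\cdot a=0$.
\end{lemma}
\begin{proof}
The class $u$ has degree zero on every curve, so its restriction to $H^2(Z\setminus Z^\circ,\QQ)$ vanishes. This gives a lift $\tilde u\in H^2_c(Z^\circ,\QQ)$. The class $u\cdot a$ is the image of the compactly supported class $\tilde u\cdot a$ on the preimage of $Z^\circ$, which is zero.
\end{proof}

\begin{lemma}\label{lem:conic}
Let $C$ be a smooth projective threefold with a morphism to $Z$ whose generic fiber is a smooth conic. Suppose that the Brauer class $\beta$ of this conic is nonzero and lies in $\Br(Z)\subset\Br(\CC(Z))$. Let $B\in H^2(Z,\ZZ)$ be a lift of $\beta$ and put $e=-K_C/2$. Then there is a class $\xi\in H^2(C,\ZZ)$ such that
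$$
\xi=e-\tfrac12B^T+v\qquad\text{in }H^2(C,\QQ),
$$
where $v$ is a rational combination of divisors which do not dominate $Z$.
\end{lemma}
\begin{proof}
The class $\beta$ vanishes in $\Br(C)\subset\Br(\CC(C))$. By the Kummer sequence, there are a divisor $h$ on $C$ and an integral class $\xi$ with $B+2\xi=[h]$. Since $K_C$ has degree $-2$ on a general fiber, we may add a multiple of $K_C$ to $\xi$, and change $h$ accordingly, so that $\xi$ has degree 0 or 1 on that fiber.

A divisor of degree 0 on the generic fiber is linearly equivalent to one which does not dominate $Z$. So if $\xi$ has degree 0, then $B$ vanishes modulo 2 on the preimage $C'$ of a dense open subset $Z'\subset Z$. We may assume that $C'\to Z'$ is smooth. Its fibers are simply connected, so $H^2(Z',\ZZ/2)\to H^2(C',\ZZ/2)$ is injective by the Leray spectral sequence. Then $\beta$ vanishes on $Z'$, a contradiction.

Hence $\xi$ has degree 1 and $h+K_C$ has degree 0. The formula holds with $v=\tfrac12(h+K_C)-\tfrac12(B-B^T)$.
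\end{proof}

\section{A parity criterion}\label{sec:criterion}
Let $U$ be a smooth quasi-projective scheme of pure dimension 6 and let $m\in\ZZ$. We say that $U$ has {\em property $(P_m)$} if there are a closed subset $D\subset U$ of dimension at most 5 and a 6-cycle $\Gamma$ supported on $D\times U$ such that
$$
[\Gamma]=m[\Delta_U]\qquad\text{in }H^{12}(U\times U,\QQ).
$$
The equality is only required with rational coefficients, but the cycle $\Gamma$ is integral. Property $(P_m)$ passes to open subsets.

\begin{proposition}\label{prop:criterion}
Let $V$ be a smooth projective sixfold and let $U\subset V$ be a dense open subset. Let $H_U\subset H^6(V,\QQ)$ be the space of transcendental classes in the image of $H^6_c(U,\QQ)$. Suppose that $w\in H^4(V,\ZZ)$ and $\theta,t\in H^6(V,\ZZ)$ satisfy the following conditions.
\begin{enumerate}[(i)]
\item\label{c1} $w$ is a Hodge class and $\Sq^2w$ is the reduction of $\theta$.
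\item\label{c2} In rational cohomology, $t\in H_U$, and $\theta$ is the sum of a Hodge class and a class $\theta'\in H_U$.
\item\label{c3} The intersection number $\theta\cdot t$ is odd.
\end{enumerate}
If $U$ has property $(P_m)$, then $m$ is even.
\end{proposition}

\begin{proof}
We first claim that
\begin{equation}\label{eq:even}
\Gamma^*\theta\cdot t\equiv0\pmod 2
\end{equation}
for every 6-dimensional subvariety $\Gamma\subset V\times V$ which does not dominate the first factor. Let $j\colon S\to V$ be a resolution of $\pr_1(\Gamma)$, so that $\dim S\le5$. Choose a resolution $W\to\Gamma$ such that the first of the two projections $p,q\colon W\to V$ factors as $p=j\circ p'$.

The class $p'_*q^*w$ is an integral Hodge class on $S$ of degree $2\dim S-8\le2$. It is algebraic by the Lefschetz $(1,1)$-theorem, and hence so is $p_*q^*w$. Therefore $\Sq^2(p_*q^*w)$ is the reduction of an algebraic class. On the other hand, \eqref{eq:wu} and \ref{c1} give
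$$
\Sq^2(p_*q^*w)=p_*q^*\theta+p_*(c_p\cdot q^*w)\qquad\text{in }H^6(V,\ZZ/2).
$$
The last term is the reduction of an integral Hodge class. So $\Gamma^*\theta=p_*q^*\theta$ is congruent modulo 2 to an integral Hodge class. As $t$ is transcendental, this proves \eqref{eq:even}.

Suppose now that $U$ has property $(P_m)$, and let $\Gamma$ be the closure in $V\times V$ of the corresponding cycle. By linearity, \eqref{eq:even} holds for $\Gamma$. If $a,b\in H_U$, then $\pr_1^*a\cdot\pr_2^*b$ comes from $H^{12}_c(U\times U,\QQ)$, and so $\Gamma_*a\cdot b=m\,(a\cdot b)$. Since $t$ and $\Gamma_*t$ are transcendental, \ref{c2} gives
$$
\Gamma^*\theta\cdot t=\theta\cdot\Gamma_*t=\theta'\cdot\Gamma_*t=m\,(\theta'\cdot t)=m\,(\theta\cdot t).
$$
The left side is even and $\theta\cdot t$ is odd, so $m$ is even.
\end{proof}

\section{A quadric bundle with Kummer discriminant}\label{sec:kummer}
Fix a transcendental number $\lambda$ and put
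$$
a(x)=x^2-1,\qquad b(y)=(y-1)(y-\lambda),\qquad g_\pm=xyz^2\mp a(x)b(y).
$$
Let $S^\circ\subset\AA^2$ be the open set where $xy\,a(x)b(y)\neq0$, and let $P^\circ=S^\circ\times\AA^1$, with last coordinate $z$. The surfaces $Z^\circ_\pm=\{g_\pm=0\}\subset P^\circ$ are disjoint \'etale double covers of $S^\circ$. It follows that the quadric bundle
$$
V^\circ=\{s_0^2-xs_1^2-ys_2^2+xys_3^2=g_+g_-s_4^2\}\subset P^\circ\times\PP^4
$$
is a smooth sixfold. Let $\pi\colon V^\circ\to P^\circ$ be the projection, let $V^\circ_\infty\subset V^\circ$ be the divisor $s_4=0$, and put
\begin{equation}\label{eq:U}
U=V^\circ\setminus V_\infty^\circ .
\end{equation}
This is an open subset of the affine hypersurface \eqref{eq:intro}. The goal of this section is the following result.

\begin{proposition}\label{prop:kummer}
If $U$ has property $(P_m)$, then $m$ is even.
\end{proposition}

We begin with the discriminant. Consider the elliptic curves
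$$
E_1\colon v_1^2=x\,a(x),\qquad E_2\colon v_2^2=y\,b(y).
$$
They are not isogenous, because $j(E_1)$ is algebraic and $j(E_2)$ is not. Setting $z=\sqrt{\pm1}\,v_1v_2/(xy)$ identifies $Z_\pm^\circ$ with an open subset of a copy $Z_\pm$ of the Kummer K3 surface of $E_1\times E_2$. Brauer classes on these surfaces are studied in \cite{SZ}. We only need one of them.

\begin{lemma}\label{lem:brauer}
The quaternion class $\beta=(x,y)\in\Br(\CC(Z_\pm))$ is nonzero and lies in $\Br(Z_\pm)$.
\end{lemma}
\begin{proof}
Let $\nu$ be the valuation of a prime divisor on $Z_\pm$. If $\nu(x)=\nu(y)=0$, then $\beta$ has no residue at $\nu$. If $\nu(x)\ne0$, then $a(x)$ is a square in the completion at $\nu$. The equation $g_\pm=0$ shows that $x$ and $y\,b(y)$ differ by a square there. So over the completion we have $\beta=(y\,b(y),y)$, and this class comes from $\Br(\CC(y))=0$. The case $\nu(y)\ne0$ is symmetric. Hence $\beta\in\Br(Z_\pm)$.

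The square roots of $x$ and $y$ define connected \'etale double covers of $E_1$ and $E_2$, and thus nonzero classes $\chi_k\in H^1(E_k,\ZZ/2)$. The pullback of $\beta$ to $\CC(E_1\times E_2)$ is the image of $\chi_1\otimes\chi_2$ under
$$
H^2(E_1\times E_2,\ZZ/2)\to\Br(E_1\times E_2)\subset\Br(\CC(E_1\times E_2)).
$$
The kernel of this map is spanned by divisor classes. Since the curves are not isogenous, divisor classes have no component in $H^1\otimes H^1$. So $\beta\ne0$.
\end{proof}

Next we resolve the divisors $\pi^{-1}(Z^\circ_\pm)$. The form $s_0^2-xs_1^2-ys_2^2+xys_3^2$ has square discriminant, so the two rulings of the corresponding quadric surface bundle are defined over $S^\circ$. Choose one of them. Each of its lines meets the plane $s_3=0$ in one point, and this identifies the parameter space of the ruling with the conic bundle
$$
C^\circ=\{s_0^2-xs_1^2-ys_2^2=0\}\subset S^\circ\times\PP^2.
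$$
Sending a point to the line of the ruling through it defines a morphism $V_\infty^\circ\to C^\circ$. We write $e=-K_{C^\circ/S^\circ}/2\in H^2(C^\circ,\QQ)$, and use the same letter for its pullbacks.

Let $C^\circ_\pm=C^\circ\times_{S^\circ}Z^\circ_\pm$. The fibers of $\pi$ over $Z_\pm^\circ$ are cones over the above quadric surfaces. Joining the lines of the ruling to the vertex gives a $\PP^2$-bundle $W^\circ_\pm\to C^\circ_\pm$ and a proper birational morphism $W_\pm^\circ\to\pi^{-1}(Z^\circ_\pm)$. This morphism is an isomorphism away from the preimage of the vertices, which has codimension 2 in $W^\circ_\pm$.

Choose smooth projective compactifications $V$, $C_\pm$ and $W_\pm$ of $V^\circ$, $C_\pm^\circ$ and $W^\circ_\pm$ such that these maps extend to morphisms
$$
i_\pm\colon W_\pm\to V,\qquad W_\pm\to C_\pm\to Z_\pm .
$$
By properness, $W_\pm^\circ$ is the full preimage of $Z_\pm^\circ$, and also of $V^\circ$. We extend $e$ to $C_\pm$ as $-K_{C_\pm}/2$, and define
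$$
\phi_\pm\colon T(Z_\pm)_\QQ\to H^6(V,\QQ),\qquad \phi_\pm(u)=i_{\pm*}(u\cdot e).
$$

\begin{lemma}\label{lem:phi}
Let $u,u'\in T(Z_\pm)_\QQ$.
\begin{enumerate}[(i)]
\item\label{p1} $i_{\pm*}u=0$ in $H^4(V,\QQ)$.
\item\label{p2} $\phi_\pm(u)$ is transcendental and lies in the image of $H^6_c(U,\QQ)$.
\item\label{p3} $\phi_\pm(u)\cdot\phi_\pm(u')=u\cdot u'$, and the images of $\phi_+$ and $\phi_-$ are orthogonal.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the sign from the notation. The involution $z\mapsto-z$ acts on $Z$ with rational quotient, so it acts by $-1$ on $T(Z)$. By Lemma~\ref{lem:compact}, $u$ therefore has an anti-invariant lift $\tilde u\in H^2_c(Z^\circ,\QQ)$. On $H^*_c(P^\circ,\QQ)$ the involution acts trivially, since it is part of an action of the connected group $\CC^\times$. Writing $\iota\colon Z^\circ\to P^\circ$ for the inclusion, we conclude that
$$
\iota_*\tilde u=0\qquad\text{in }H^4_c(P^\circ,\QQ).
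$$

\ref{p1}: The map $W^\circ\to\pi^{-1}(Z^\circ)$ is proper and birational, and $\pi$ is flat. So $i_*\tilde u=\pi^*\iota_*\tilde u=0$ in $H^4_c(V^\circ,\QQ)$. The image of this class in $H^4(V,\QQ)$ is $i_*u$.

\ref{p2}: The class $\phi(u)$ is transcendental because $\phi$ is a morphism of Hodge structures, up to a Tate twist. It is the image of $i_*(\tilde u\cdot e)\in H^6_c(V^\circ,\QQ)$. The map $i$ is transverse to $V_\infty^\circ$, and it identifies $i^{-1}(V_\infty^\circ)$ with $V^\circ_\infty\cap\pi^{-1}(Z^\circ)$, compatibly with the maps to $C^\circ$. By the projection formula, the restriction of $i_*(\tilde u\cdot e)$ to $V_\infty^\circ$ is therefore $e\cdot\pi^*\iota_*\tilde u=0$. The claim follows from the exact sequence
$$
H^6_c(U,\QQ)\to H^6_c(V^\circ,\QQ)\to H^6_c(V^\circ_\infty,\QQ).
$$

\ref{p3}: The restriction of $u$ to $Z^\circ$ extends to a tubular neighbourhood of $Z^\circ$ in $P^\circ$. The projection formula over this neighbourhood gives $i^*i_*(u\cdot e)=u\cdot i^*i_*e$ on $W^\circ$. If $\tilde u'$ is a compactly supported lift of $u'$, we get
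$$
\phi(u)\cdot\phi(u')=\int_{W^\circ}\tilde u'\cdot u\cdot e\cdot i^*i_*e=(u\cdot u')\int_{W_p}e\cdot i^*i_*e,
$$
where $W_p$ is the fiber over a point $p\in Z^\circ$. On $W_p$, the class $e$ is that of a plane $\Pi$ of the chosen ruling. Let $F$ be the fiber of $V^\circ\to S^\circ$ containing $\Pi$, a smooth projective fourfold. The restriction of $i_*e$ to $F$ is $[\Pi]+[\Pi_1]$, where $\Pi_1$ is a plane over the conjugate point of $Z^\circ$ and so is disjoint from $\Pi$. The last integral is thus the self-intersection of $\Pi$ in $F$.

Two different planes of the ruling meet only at the vertex of the cone. There $s_0/s_4,\dots,s_3/s_4$ are local coordinates on $F$, in which the two planes are complementary linear subspaces. So the self-intersection is 1.

Finally, $\phi_+(u)$ restricts to zero on $W_-^\circ$ because $Z^\circ_+\cap Z^\circ_-=\emptyset$. It is therefore orthogonal to the image of $\phi_-$, by Lemma~\ref{lem:compact}.
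\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kummer}]
We construct the three classes required by Proposition~\ref{prop:criterion}. By Lemma~\ref{lem:brauer}, we may choose lifts $B_\pm\in H^2(Z_\pm,\ZZ)$ of $\beta$ and classes $u_\pm\in T(Z_\pm)$ such that both numbers $B_\pm\cdot u_\pm$ are odd. Lemma~\ref{lem:conic}, applied to $C_\pm$, gives classes $\xi_\pm\in H^2(W_\pm,\ZZ)$ with
\begin{equation}\label{eq:xi}
\xi_\pm=e-\tfrac12B_\pm^T+v_\pm
\end{equation}
in rational cohomology. Here $v_\pm$ is a rational divisor class which vanishes over a dense open subset of $Z_\pm$.

\smallskip\noindent\textit{Step 1: the classes $w$ and $\theta$.}
Let $c=K_{W_+}-i_+^*K_V$ and define
$$
w=i_{+*}\xi_+,\qquad \theta=i_{+*}(\xi_+^2+c\cdot\xi_+).
$$
By \eqref{eq:xi} and Lemma~\ref{lem:phi}\ref{p1}, we have $w=i_{+*}(e+v_+)$ in rational cohomology, so $w$ is a Hodge class. By \eqref{eq:wu}, the reduction of $\theta$ is $\Sq^2w$.

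Outside a subset of codimension 2, $W_+^\circ$ is identified with the smooth locus of the principal divisor $\{g_+=0\}\subset V^\circ$. So $c$ vanishes on $W_+^\circ$, by adjunction. Lemma~\ref{lem:compact} now gives $B_+^T\cdot c=B_+^T\cdot v_+=0$. Moreover, $(B_+^T)^2$ is a rational multiple of the class of a fiber of $W_+\to Z_+$. Substituting \eqref{eq:xi} into the definition of $\theta$, we find
\begin{equation}\label{eq:theta}
\theta=-\phi_+(B_+^T)+(\text{a rational Hodge class}).
\end{equation}

\smallskip\noindent\textit{Step 2: the class $t$.}
Let $f\in H^6(V,\ZZ)$ be the class of a fiber of $\pi$. As $\pi$ is flat and proper over $P^\circ$, all its fibers have this class, including the cones over $Z^\circ_+$ and $Z_-^\circ$. By \eqref{eq:xi} and Lemma~\ref{lem:compact},
$$
i_{\pm*}(u_\pm\cdot\xi_\pm)=\phi_\pm(u_\pm)-\tfrac12(B_\pm\cdot u_\pm)f
$$
in rational cohomology. The number $k=\tfrac12(B_+\cdot u_++B_-\cdot u_-)$ is an integer, so
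$$
t=i_{+*}(u_+\cdot\xi_+)+i_{-*}(u_-\cdot\xi_-)+kf
$$
is an integral class. In rational cohomology it satisfies
\begin{equation}\label{eq:t}
t=\phi_+(u_+)+\phi_-(u_-).
\end{equation}

\smallskip\noindent\textit{Step 3: the conditions of Proposition~\ref{prop:criterion}.}
Condition~\ref{c1} was checked in Step 1. Condition~\ref{c2} follows from \eqref{eq:theta}, \eqref{eq:t} and Lemma~\ref{lem:phi}\ref{p2}. By Lemma~\ref{lem:phi}\ref{p3},
$$
\theta\cdot t=-\phi_+(B_+^T)\cdot\phi_+(u_+)=-B_+\cdot u_+ .
$$
This is odd, which is condition~\ref{c3}.
\end{proof}

\begin{remark}
The second Kummer surface is used only in Step 2, to make the coefficient of $f$ an integer. Since $\Sq^2w$ pairs nontrivially with the transcendental class $t$, the class $w$ is not algebraic. Thus the integral Hodge conjecture fails for $V$, as it does for the original examples of Colliot-Th\'el\`ene--Ojanguren (see \cite{CTV}). What matters here is that the failure is detected by the middle cohomology of $U$.
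\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Property $(P_m)$ specializes in smooth families, with no properness assumption.

\begin{lemma}\label{lem:spec}
Let $\mathcal U\to S$ be a smooth quasi-projective morphism of relative dimension $6$, with $S$ an irreducible variety. Suppose that the set of $s\in S$ for which $\mathcal U_s$ has property $(P_m)$ is not contained in a countable union of proper closed subsets. Then every fiber has property $(P_m)$.
\end{lemma}
\begin{proof}
Embed $\mathcal U$ in a projective space over $S$. The pairs $(D,\Gamma)$ on the fibers are parametrized, through their closures, by countably many $S$-schemes of finite type, built from relative Hilbert schemes. In each of these, take the Zariski closure of the set of pairs with $[\Gamma]=m[\Delta]$. By assumption, some irreducible component $S'$ of one of these closures dominates $S$.

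Shrink $S'$ so that it is smooth, the components of the universal cycle are flat over it, and the pullback of $\mathcal U\times_S\mathcal U$ is a topological fiber bundle over it. The equality $[\Gamma]=m[\Delta]$ holds at some point of $S'$, and hence at all points.

Fix $s_0\in S$. There is a smooth connected curve $T$ with a point $0$ and a morphism $T\to S$ sending $0$ to $s_0$, whose restriction to $T\setminus\{0\}$ lifts to $S'$. Pull back $\mathcal U$ to $T$. Let $\mathcal D\subset\mathcal U_T$ and $\mathcal G$ be the closures of the families of subsets $D$ and cycles $\Gamma$ over $T\setminus\{0\}$. Then $\dim\mathcal D_0\le5$, and the specialized cycle $\mathcal G_0$ is supported on $\mathcal D_0\times\mathcal U_{s_0}$.

The class $\gamma=[\mathcal G]-m[\Delta]$ on the smooth variety $\mathcal U_T\times_T\mathcal U_T$ restricts to zero on the fibers over $T\setminus\{0\}$. Since the map to $T$ is a submersion, any compact singular cycle in the fiber over $0$ can be moved into a nearby fiber. So $\gamma$ vanishes on all such cycles. This means that $[\mathcal G_0]=m[\Delta]$ in the rational cohomology of $\mathcal U_{s_0}\times\mathcal U_{s_0}$.
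\end{proof}

It remains to relate \eqref{eq:intro} to quartics. Following the idea of \cite[Section~4]{BBPZ}, we use the Segre embedding of $(\PP^1)^3$ in $\PP^7$ and let $s_0,\dots,s_3$ be rescaled normal coordinates.

\begin{lemma}\label{lem:quartic}
There is a polynomial $F\in\CC[\tau,x,y,z,s_0,\dots,s_3]$ such that $F=0$ is the equation \eqref{eq:intro} for $\tau=0$, and becomes an equation of degree at most $4$ after an automorphism of $\AA^7$ for every $\tau\ne0$.
\end{lemma}
\begin{proof}
Take coordinates $x,y,z,p_0,p_1,p_2,p_3$ on $\AA^7$ and consider the quadrics
$$
R_0=p_0-xy,\qquad R_1=p_1-yz,\qquad R_2=p_2-xz,\qquad R_3=p_3-zp_0 .
$$
Then $x,y,z,R_0,\dots,R_3$ is another coordinate system on $\AA^7$. We need four more quadrics:
\begin{align*}
Q_1&=xp_1-zp_0=xR_1-zR_0, & Q_3&=xp_3-p_0p_2=xR_3-p_0R_2,\\
Q_2&=yp_2-zp_0=yR_2-zR_0, & Q_4&=yp_3-p_0p_1=yR_3-p_0R_1.
\end{align*}
Finally, the quadrics
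$$
G_\pm=p_1p_2\mp(p_0-x-y+1)(p_0-\lambda x+y-\lambda)
$$
restrict to $g_\pm$ on the locus $R_0=\dots=R_3=0$. For $\tau\ne0$, the polynomial
$$
F=\tau^{-6}R_0^2-\tau^{-4}(R_1Q_1+R_2Q_2)+\tau^{-2}Q_3Q_4-G_+G_-
$$
has degree at most 4 in $x,y,z,p_0,\dots,p_3$. Substitute
$$
R_0=\tau^3s_0,\qquad R_1=\tau^2s_1,\qquad R_2=\tau^2s_2,\qquad R_3=\tau s_3 .
$$
The $p_k$ become polynomials in $\tau,x,y,z,s_0,\dots,s_3$, and
\begin{align*}
F={}&s_0^2-s_1(xs_1-\tau zs_0)-s_2(ys_2-\tau zs_0)\\
&+(xs_3-\tau p_0s_2)(ys_3-\tau p_0s_1)-G_+G_- .
\end{align*}
At $\tau=0$, this is $s_0^2-xs_1^2-ys_2^2+xys_3^2-g_+g_-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The monodromy group of the family of smooth quartic sixfolds has finite index in the orthogonal group of $H^6_\prim(X,\ZZ)$ \cite{Bea}. For very general $X$, the Mumford--Tate group contains a finite index subgroup of the monodromy group, and hence contains the special orthogonal group. So $H^6_\prim(X,\QQ)$ is a simple Hodge structure whose endomorphisms are scalars. It follows that every 6-cycle $\Gamma$ on $X\times X$ preserves $H^6_\prim(X,\ZZ)$ and acts on it by an integer $m(\Gamma)$.

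Suppose that $\Gamma$ is supported on $D\times X$, and let $X^\circ=X\cap\AA^7$. Since $X^\circ$ is affine, $H^{12}(X^\circ\times X^\circ,\QQ)$ is dual to $H^6_c(X^\circ,\QQ)^{\otimes2}$. The image of $H^6_c(X^\circ,\QQ)$ in $H^6(X,\QQ)$ is primitive, because the hyperplane class vanishes on $X^\circ$. Hence $[\Gamma]=m(\Gamma)[\Delta]$ on $X^\circ\times X^\circ$, and $X^\circ$ has property $(P_{m(\Gamma)})$.

Assume that the first assertion of the theorem fails. Then there is an odd integer $m$ such that the quartics for which $X^\circ$ has property $(P_m)$ do not lie in a countable union of proper closed subsets. Apply Lemma~\ref{lem:spec} to the relative smooth locus of the universal hypersurface of degree at most 4 in $\AA^7$. It shows that the smooth locus of every such hypersurface has property $(P_m)$.

Now apply Lemma~\ref{lem:spec} to the relative smooth locus of the family $\{F=0\}\to\AA^1$ in Lemma~\ref{lem:quartic}. All fibers with $\tau\ne0$ have property $(P_m)$, and hence so does the fiber at $\tau=0$. That fiber contains the variety $U$ of \eqref{eq:U} as an open subset. This contradicts Proposition~\ref{prop:kummer}.

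Finally, $X\times\mathrm{pt}$ acts as zero on $H^6(X,\ZZ)$, and the primitive lattice is saturated in $H^6(X,\ZZ)$. So if \eqref{eq:dec} held modulo 2, then $m(\Gamma)$ would be odd.
\end{proof}

\begin{remark}\label{rem:sharp}
The value $m(\Gamma)=6$ occurs, by a standard argument with tangent lines. A quartic sixfold contains a plane $\Lambda$ \cite[Theorem~2.1]{DM}. Over $\CC(X)$, the generic point $\eta$ lies on the cubic surface residual to $\Lambda$ in the 3-space spanned by $\Lambda$ and $\eta$. After an extension of degree at most 2, some line has contact of order at least 3 with this surface at $\eta$. Moving the line into $\Lambda$ and taking the norm shows that $6\eta$ is rationally equivalent to a zero-cycle on $\Lambda$. Hence $6\Delta_X$ has a Chow decomposition. The integers in Theorem~\ref{thm:main} therefore form either the group $2\ZZ$ or the group $6\ZZ$. We do not know which.
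\end{remark}

\section{Stable birational types}\label{sec:stable}
We now deduce Corollary~\ref{cor:main}. The first part uses Voisin's transposition argument for cubics \cite[Theorem~1.3]{VoiCubic}, and the other two follow her strategy for threefolds \cite{VoiFano}. Let $X$ be very general. We write $H=H^6_\prim(X,\ZZ)$ and keep the notation $m(\Gamma)$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
\ref{cor1}: The transpose of $\Gamma$ acts on $H$ by the adjoint of a scalar, so $m(\Gamma^t)=m(\Gamma)$. By Theorem~\ref{thm:main}, $m(\Gamma)$ is therefore also even when $\Gamma$ is supported on $X\times D$.

Suppose that $\CH_0(D_L)\to\CH_0(X_L)$ is surjective for $L=\CC(X)$ and some closed $D\subsetneq X$. We apply this to the generic point and take closures. After enlarging $D$, we get $\Delta_X=\Gamma_1+\Gamma_2$ in $\CH_6(X\times X)$, with $\Gamma_1$ supported on $D\times X$ and $\Gamma_2$ on $X\times D$. Then $1=m(\Gamma_1)+m(\Gamma_2)$ is even, which is absurd.

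\ref{cor2}: A stable birational equivalence gives correspondences
$$
\Phi\in\CH_6(X\times Y),\qquad \Psi\in\CH_{\dim Y}(Y\times X)
$$
which induce inverse isomorphisms on $\CH_0$ over every extension field. Evaluating at the generic point of $X$ shows that $\Psi\circ\Phi-\Delta_X$ is rationally equivalent to a cycle supported on $D\times X$, for some closed $D\subsetneq X$ (compare \cite[Section~3]{VoiFano}). So $m(\Psi\circ\Phi)$ is odd. In particular, it is nonzero, and $\Psi^*\colon H_\QQ\to H^6(Y,\QQ)$ is an injective morphism of Hodge structures.

If $\dim Y<6$, then $\Psi$ is supported on $Y\times D'$ for some closed $D'\subsetneq X$, so $\Psi\circ\Phi$ is supported on $X\times D'$. Then $m(\Psi\circ\Phi)$ is even, a contradiction.

\ref{cor3}: If a smooth quartic sixfold $X'$ is stably birational to $X$, then \ref{cor2} gives an isomorphism of Hodge structures $H^6_\prim(X',\QQ)\simeq H_\QQ$. We show that this leaves finitely many possibilities for $X'$.

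The moduli space of quartic sixfolds has dimension 266. Choose a family of smooth quartic sixfolds over a smooth irreducible variety $M$, such that the map to the moduli space is dominant and quasi-finite, and the monodromy group $G_0$ is neat. By \cite{Bea}, $G_0$ is a lattice in $O(H_\RR)$. Let $\mathcal P$ be the period domain. The period map $M\to G_0\backslash\mathcal P$ is generically an immersion, by the infinitesimal Torelli theorem \cite[Chapter~6]{VoiBook}, and it extends to a proper map on a partial compactification $\overline M$ \cite[Section~9]{Gri}. The image of the corresponding $G_0$-cover of $\overline M$ is thus an irreducible closed analytic subset $\mathcal Y\subset\mathcal P$ of dimension 266.

The stabilizer $G\subset O(H_\RR)$ of $\mathcal Y$ is a closed subgroup containing $G_0$. By Borel's density theorem, its Lie algebra is an ideal of the simple Lie algebra $\mathfrak{so}(H_\RR)$. This ideal is zero, since $\dim\mathcal Y<\dim\mathcal P$. So $G$ is discrete, and the lattice $G_0$ has finite index in $G$.

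Let $\Sigma\subset O(H_\RR)$ be the countable subgroup of elements proportional to a rational matrix, and let $p\in\mathcal Y$ be a period point of $X$. The polarization of $H_\QQ$ is unique up to a scalar, so the period points of $X'$ lie in $\Sigma p$. Each of the following is a countable union of locally closed analytic sets of dimension less than 266:
\begin{itemize}
\item the union of the sets $\mathcal Y\cap\sigma\mathcal Y$ for $\sigma\in\Sigma\setminus G$;
\item the set of period points of smooth quartics which do not occur in the family over $M$;
\item the set of points of $\mathcal Y$ over which $\overline M\to G_0\backslash\mathcal P$ has an infinite fiber.
\end{itemize}
As $X$ is very general, the orbit $\Sigma p$ avoids all three. Hence $X'$ occurs in the family over $M$ and has a period point in $\Sigma p\cap\mathcal Y\subset Gp$. This set is finite modulo $G_0$, and each of its points has finitely many preimages in $M$.
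\end{proof}

\begin{remark}
A generic Torelli theorem for the rational Hodge structure of quartic sixfolds would improve \ref{cor3} to the statement that $X'\simeq X$. Donagi's theorem \cite{Don} does not apply, because the degree 4 divides the number of variables.
\end{remark}

\end{document}
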